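\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Dia}{\Diamond}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

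\title[Minimal hypersurfaces near quadratic cylinders]{Singular sets of minimal hypersurfaces near quadratic cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a singular point of a minimal hypersurface in Euclidean space whose tangent cone is the product of a line and an area-minimizing quadratic cone is either isolated, or lies in the interior of a real-analytic arc that makes up the whole singular set nearby. We assume no symmetry and nothing about the size of the singular set. By examples of Simon, the statement fails for smooth ambient metrics. We regard the hypersurface as a family of cones over a line and expand it in terms of functions on this line, one of which is the obstruction to remaining conical at the next scale. This function has an almost holomorphic extension, and we show that it cannot vanish to infinite order unless it vanishes identically.
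\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The singular set of an area-minimizing hypersurface has codimension at least seven \cite{Fe} and is rectifiable \cite{Si95,NV}. Little is known about its local structure, even in $\R^9$, the first dimension in which it need not be discrete. Simon \cite{Si23} showed that every closed subset of a line is the singular set of a stable minimal hypersurface, for some smooth metric arbitrarily close to the Euclidean one. The tangent cones in these examples are the simplest possible ones, products of a line with a quadratic cone. To our knowledge it has remained open whether such behavior can occur for the Euclidean metric. In this paper we show that at points with these tangent cones it cannot: the singular set is locally a single point or an analytic arc.

Our starting point is the method developed by Hein and Tosatti \cite{HT} for collapsing Calabi-Yau metrics. They expand the solution of an equation on a fiber space with small fibers in terms of functions on the base, each of which is the obstruction to a better H\"older estimate for the remainder, and they close the estimates using Liouville theorems on cylinders. We apply this scheme to a minimal hypersurface, whose fibers are the slices orthogonal to the axis of the tangent cone. The main new ingredient is that we carry it out for complex values of the base variable, which leads to a unique continuation theorem for the obstruction.

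\subsection{Setup}
Let $n=k_1+k_2+1$ and let
\[
\bC=\{(x',x'')\in\R^{k_1+1}\times\R^{k_2+1}: k_2|x'|^2=k_1|x''|^2\}\subset\R^{n+1}.
\]
We always assume that this minimal cone is area-minimizing. This means that $k_1,k_2\geq1$ and $k_1+k_2\geq7$, or that $(k_1,k_2)$ is one of $(3,3)$, $(2,4)$, $(4,2)$. The case $(3,3)$ is the Simons cone. A \emph{quadratic cylinder} is the image of such a $\bC\times\R\subset\R^{n+2}$ under a rotation. Points of $\R^{n+1}\times\R$ are written $(x,y)$.

\subsection{The singular set near a quadratic cylinder}

\begin{mtheorem}\label{thmA}
Let $M$ be a stationary integral $(n+1)$-varifold in a neighborhood of $0\in\R^{n+2}$. Suppose that the dilations $\lambda M$ converge to $\bC\times\R$ with multiplicity one as $\lambda\to\infty$. Then one of the following holds.
\begin{enumerate}
\item The origin is an isolated point of $\sing M$.
\item In a neighborhood of the origin, $\sing M$ is the graph $\{(\bc(y),y):|y|<\rho\}$ of a real-analytic function $\bc$. At every point of this arc, a rotation of $\bC\times\R$ with multiplicity one is a tangent cone of $M$.
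\end{enumerate}
\end{mtheorem}

Both cases occur, the first by \cite{Sz2}. For area-minimizers the uniqueness of the tangent cone is known, and we obtain the following.

\begin{mtheorem}\label{thmB}
Let $M$ be an area-minimizing boundary in an open subset of $\R^{n+2}$. The set of points at which some tangent cone is a quadratic cylinder is relatively open in $\sing M$. It is the disjoint union of a set of isolated points of $\sing M$ and an embedded real-analytic $1$-manifold without boundary.

If at every other singular point some tangent cone has an isolated singularity, then $\sing M$ is a locally finite disjoint union of points and properly embedded real-analytic curves. If in addition $\sing M$ is compact, it consists of finitely many points and finitely many closed curves.
\end{mtheorem}

Thus a point with a quadratic cylinder as its tangent cone is never the endpoint of a singular arc, a point of a singular Cantor set, or a limit of isolated singularities. We do not treat other cones, axes of higher dimension, or curved ambient metrics.

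\subsection{Previous work}
Simon \cite{Si93} proved $C^{1,\alpha}$ regularity of the singular set near cylindrical tangent cones, under hypotheses on Jacobi fields and assuming that the set of points of high density has no gaps. Uniqueness of $\bC\times\R$ as a tangent cone of an area-minimizer is due to Simon \cite{Si94} for $n\geq8$, to Sz\'ekelyhidi \cite{Sz1} for the Simons cone, and to Firester-Tsiamis-Wang \cite{FTW} in the remaining case. Edelen-Spolaor \cite{ES} described minimal hypersurfaces close to $\bC$ itself, and Liouville theorems for $\bC\times\R$ were proved in \cite{Si21,ESz}. When $\bC$ is replaced by a union of half-lines, analyticity of the junction was proved in \cite{KNS,Kr}.

The closest result to ours is due to Sz\'ekelyhidi \cite{Sz2}. He showed that a minimal hypersurface which approaches $\bC\times\R$ to infinite order coincides with it near the origin. For $n\geq8$ he deduced that an $O(k_1+1)\times O(k_2+1)$-invariant hypersurface with this tangent cone is either the cylinder or has an isolated singularity. Without symmetry the axis can bend and the cones can rotate along it. There is then no given solution to compare $M$ with, and this is the difficulty that we have to overcome.

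\subsection{Overview of the proofs}
Let $r=|x|$, and let $r^{\gamma}$ and $r^{\gamma^-}$, with $\gamma^-<\gamma<0$, be the two radial Jacobi fields of $\bC$. At small scales the slice of $M$ over $y$ looks like a translated and rotated cone, plus a term $w(y)r^\gamma$. This term is the obstruction: the slice stays conical down to $r\sim|w(y)|^{1/(1-\gamma)}$, where it turns into a smooth Hardt-Simon leaf. We want to show that $w$ has isolated zeros or vanishes identically. The function $w$ need not be analytic, because of the influence of the regions where $M$ is not conical.

For $r_l=2^{-l}$ we therefore switch off the nonlinear part of the equation in $\{r<r_l\}$. The solution $f_l$ of this truncated equation extends holomorphically in $y$ to a domain $\Omega_l$. On $\Omega_l$, Cauchy estimates make the base derivatives small, and the spectrum of the fiber then gives an expansion of $f_l$ with a holomorphic obstruction function $w_l$ (Theorem \ref{expansion}). The next domain $\Omega_{l+1}$ is essentially the part of $\Omega_l$ where $|w_l|\ll r_l^{1-\gamma}$. Because of the gap between $\gamma^-$ and $\gamma$, the difference $w_{l+1}-w_l$ is smaller than $r_l^{1-\gamma}$ by a positive power of $r_l$ divided by the distance to $\de\Omega_l$.

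If the $\Omega_l$ shrink to the origin at a polynomial rate in $r_l$, then $w_l$ is asymptotic to a monomial, and the singularity is isolated. Otherwise we glue the $w_l$ to a function $W$ that is flat at the origin and satisfies, roughly, $|\db W|\leq|W|^{1+\sigma}$. A weighted Cauchy-Pompeiu formula then shows that the $\Omega_l$ contain a fixed neighborhood of the origin (Theorem \ref{UC}). The inequality for $\db W$ only holds with $|W|$ replaced by a supremum over a triangle with its base on the real axis. It is therefore essential that our linear estimates allow complex contours of arbitrarily large slope, which makes these triangles thin.

Apart from \cite{HT}, we borrow several classical ideas: weighted estimates on cones \cite{CHS}, sliding of the foliation of \cite{HS}, deformation of a real variable into the complex plane \cite{AC}, Carleman's weighted Cauchy formula \cite{Ca}, and almost holomorphic extensions \cite{Dy}.

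\subsection{Organization of the paper}
Section \ref{s:linear} contains the norms and the linear theory. In Section \ref{s:obstr} we construct the truncated solutions and the obstruction function. Section \ref{s:UC} proves the unique continuation theorem, and Theorems \ref{thmA} and \ref{thmB} are deduced in Section \ref{s:main}.

\section{H\"older norms and linear estimates}\label{s:linear}

\subsection{The minimal surface operator}
Let $\Sigma$ be the link of $\bC$ and $\nu$ a unit normal of $\bC$. Functions on $\bC$ are defined away from the vertex. The Jacobi operator of $\bC\times\R$ is
\[
L=L_\bC+\de_y^2,\qquad L_\bC=\de_r^2+\tfrac{n-1}{r}\de_r+r^{-2}(\Delta_\Sigma+n-1).
\]
Since $\Sigma$ is a product of two spheres, the first three eigenvalues of $-\Delta_\Sigma$ are $0$, $n-1$ and $2(n-1)$. The eigenspaces $\cV_1,\cV_2,\cV_3$ consist of the constants, the functions $c\cdot\nu$ with $c\in\R^{n+1}$, and the normal components of infinitesimal rotations. We write $\pi_j$ for the $L^2(\Sigma)$-projection onto $\cV_j$. The $j$-th eigenvalue $\lambda_j$ gives Jacobi fields of degrees $\gamma_j^-<\gamma_j^+$, the roots of $t(t+n-2)=\lambda_j-(n-1)$. As $n\geq7$,
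\[
\gamma:=\gamma_1^+\in[-2,-1),\quad \gamma_2^+=0,\quad\gamma_3^+=1<\gamma_4^+,\quad \gamma_j^-\leq\gamma^-:=2-n-\gamma\leq\gamma-1 .
\]
We fix $a\in(0,1)$ with $1+a<\gamma_4^+$ and put
\begin{equation}\label{exponents}
\beta=\gamma-\tfrac12,\qquad \ve=\frac{a(\gamma-\beta)}{1+a-\beta},\qquad\sigma=\frac{\ve}{2(1-\gamma)} .
\end{equation}
We then fix $\kappa\geq2$ so large that
\begin{equation}\label{kappa}
K_0:=\frac{\kappa+1}{\kappa-1}<1+\sigma .
\end{equation}
In Sections \ref{s:linear} and \ref{s:obstr}, constants $C$ depend only on $\bC$ and these choices, unless we indicate otherwise.

Decompose a function $f$ on $\bC\times\R$ as $f=\bc_f(r,y)\cdot\nu+f^\perp$ with $\pi_2f^\perp=0$, and define
\[
V_f=\bc_f+f^\perp\nu,\qquad X_f(x,y)=(x+V_f(x,y),\,y).
\]
In this parametrization, adding $c\cdot\nu$ to $f$ translates the hypersurface exactly by $(c,0)$. If $\nabla V_f$ is small, $X_f$ is an immersion, and it is minimal if and only if the $\nu$-component of its mean curvature vector vanishes. This component has the form
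\[
Lf-Q(f),\qquad Q(f)=r^{-1}\mathcal Q(x/r,\nabla V_f,r\nabla^2V_f),
\]
where $\mathcal Q$ is smooth, and in its last two arguments is holomorphic near $0$ and vanishes to second order. So $Q$ makes sense for complex-valued $f$.

\subsection{Contours and H\"older norms}
A \emph{domain} is a set $\Omega=\{y\in\C:|\Im y|<h(\Re y)\}$, where $h\geq0$ is compactly supported and $\kappa$-Lipschitz. We allow $\Omega=\emptyset$. The domains are exactly the bounded unions of \emph{diamonds}
\[
\Dia(\xi,\rho)=\{y:|\Re y-\xi|+\kappa^{-1}|\Im y|<\rho\},\qquad \xi\in\R .
\]
For $g>0$, let $\Omega_g$ be the domain defined by $(h-\kappa g)_+$. Thus $\Dia(\xi,\rho)_g=\Dia(\xi,\rho-g)$.

Let $c_0\leq1/100$ be a small constant, fixed below. A \emph{contour} for $\Omega$ is a function $\psi=\mu\psi_0$, where $|\mu|<1$ and $\psi_0(r,\xi)$ is smooth and real, with
\[
|\psi_0|\leq(h(\xi)-c_0r)_+,\quad|\de_\xi\psi_0|\leq\kappa,\quad|\de_r\psi_0|\leq3c_0,\quad|\nabla^j\psi_0|\leq\Lambda r^{1-j}\ \ (j=2,3,4).
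\]
Contours form a convex set. We identify $\psi$ with its graph $\{(x,\xi+i\psi(|x|,\xi))\}\subset\bC\times\C$, and let $\wh\Omega$ be the union of these graphs. It is the union of $\bC\times\R$ and the open set $\wh\Omega^\circ=\wh\Omega\cap\{h(\Re y)>c_0|x|\}$. Mollifying $(h-2c_0r)_+$ at a small multiple of the scale $r$ gives a function $\psi_0\geq(h-3c_0r)_+$ as above, once $\Lambda=\Lambda(\kappa,c_0)$ is large. We fix such a $\Lambda$. Then
\begin{equation}\label{disc}
\{|x|\leq8g\}\times\{|y'-y|\leq g/4\}\subset\wh\Omega^\circ\qquad\text{for }y\in\Omega_g .
\end{equation}

A function on $\wh\Omega$ is called \emph{holomorphic} if it is continuous, and holomorphic in $y$ on $\wh\Omega^\circ$. It is then determined by its restriction to $\bC\times\R$. Let $\|u\|_{j,r}$ be the supremum, over all contours $\psi$ and all $\xi_0$, of the scale-invariant $C^{j,1/2}$ norm of $u(x,\xi+i\psi)$ on the box $\{r\leq|x|\leq2r,\ |\xi-\xi_0|\leq r\}$. Let $\cX^j_s(\Omega)$ be the Banach space of holomorphic functions with $\sup_rr^{-s}\|u\|_{j,r}<\infty$. For $\Omega=\emptyset$ this is the usual weighted H\"older space. Passing to a smaller domain does not increase these norms.

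Along a contour, $\de_y$ and $\de_r$ are given by
\begin{equation}\label{along}
\de_y=(1+i\psi_\xi)^{-1}\de_\xi\qquad\text{and}\qquad\de_r-i\psi_r\de_y .
\end{equation}
Outside $\wh\Omega^\circ$ all contours vanish with their derivatives. Hence differentiation maps $\cX^j_s$ to $\cX^{j-1}_{s-1}$. For $\psi_r=0$, the principal symbol of $-(1+i\psi_\xi)L$ along the contour has real part at least $(1+\kappa^2)^{-1}$ on unit covectors. We take $c_0$ so small that this operator is uniformly strongly elliptic on every contour. Scale-invariant interior Schauder estimates then hold uniformly \cite{DN}.

We also write $\|\cdot\|_{j,r}$ for the analogous norms of functions on $\bC$. In the situation of \eqref{disc}, for $r\leq g$, the norms at a fixed $y$ are controlled by the contour norms, by the Cauchy estimates. Finally put $[f]_r=\|\nabla V_f\|_{1,r}$. Then $[f]_r\leq Cr^{-1}\|f\|_{2,r}$, and if $[f]_r$ and $[f']_r$ are small,
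\begin{equation}\label{Qest}
Q(0)=0,\qquad \|Q(f)-Q(f')\|_{0,r}\leq Cr^{-1}([f]_r+[f']_r)[f-f']_r .
\end{equation}

\subsection{The Green operator}
Let $d=d_\bC(x,x')$. We use the Gaussian bound for the heat kernel of the Friedrichs extension of $L_\bC$, see \cite{HZ}:
\begin{equation}\label{gauss}
0\leq p_t(x,x')\leq Ct^{-n/2}\big(1+\sqrt t/r\big)^{-\gamma}\big(1+\sqrt t/r'\big)^{-\gamma}e^{-cd^2/t}.
\end{equation}
The Green function of $-L$ is $G(x,x',y-y')$, where
\begin{equation}\label{green}
G(x,x',\zeta)=\int_0^\infty p_t(x,x')(4\pi t)^{-1/2}e^{-\zeta^2/4t}\,dt .
\end{equation}

\begin{lemma}\label{kernel}
There is $c_1>0$ such that, for $x\neq x'$, $G$ extends holomorphically to $\{|\Im\zeta|<2\kappa|\Re\zeta|+c_1d\}$ and satisfies, with $\Delta=d+|\zeta|$,
\[
|G|\leq C\Delta^{1-n}(1+\Delta/r)^{-\gamma}(1+\Delta/r')^{-\gamma}.
\]
\end{lemma}

\begin{proof}
For real $\zeta$ (including the case $x=x'$, $\zeta\neq0$), and for $|\zeta|\leq2c_1d$ with $c_1^2=c/2$, insert \eqref{gauss} into \eqref{green}. The integral converges because $n+2\gamma>1$. At all other points of the region we have $|\Re\zeta|\geq\Delta/C$, and by evenness we may assume $\Re\zeta>0$. Let $m_{x,x'}$ be the kernel of the spectral measure of $-L_\bC$. Then
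\[
G(x,x',\zeta)=\int_0^\infty\frac{e^{-\zeta\sqrt\lambda}}{2\sqrt\lambda}\,dm_{x,x'}(\lambda)
\]
for $\zeta>0$. This formula gives a holomorphic extension to $\Re\zeta>0$, and by Cauchy-Schwarz $|G(x,x',\zeta)|^2\leq G(x,x,\Re\zeta)\,G(x',x',\Re\zeta)$. Now use the bound for real $\zeta$.
\end{proof}

We require that $6c_0\leq c_1$. This completes the choice of $c_0$.

\begin{proposition}\label{iso}
For $\gamma^-<s<\gamma$, the map $L:\cX^2_s(\Omega)\to\cX^0_{s-2}(\Omega)$ is an isomorphism. The norm of its inverse is bounded independently of $\Omega$, and on $\bC\times\R$ the inverse is given by the kernel $-G$.
\end{proposition}

\begin{proof}
Suppose that $u$ is a real solution of $Lu=0$ on $\bC\times\R$ with $0<\sup r^{-s}u=A<\infty$. After dilating, translating in $y$ and passing to a limit, the supremum is attained. This contradicts $L(Ar^s-u)<0$. So $L$ is injective.

Let $S\in\cX^0_{s-2}(\Omega)$ have norm $1$. For $(x,y)$ on a contour $\psi$, define
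\[
u(x,y)=-\int_\bC\int_{\Gamma(x')}G(x,x',y-y')S(x',y')\,dy'\,dx',
\]
where $\Gamma(x')=\{\xi+i\psi(|x'|,\xi):\xi\in\R\}$. Here $|\Im(y-y')|\leq\kappa|\Re(y-y')|+3c_0d$, so Lemma \ref{kernel} applies. The inner integral is at most
\[
Cd^{2-n}(1+d/r)^{-\gamma}(1+d/r')^{-\gamma}r'^{\,s-2}.
\]
This is integrable at $r'=0$ because $s>\gamma^-$, and at $r'=\infty$ because $s<\gamma$. Hence $|u|\leq Cr^s$.

Any two contours through $(x,y)$ are joined by a segment of contours through $(x,y)$. So by Cauchy's theorem the inner integral does not depend on $\psi$. For $x'\neq x$, the inner integral over a fixed $\Gamma(x')$ is holomorphic in $y$ near the given point. Nearby points of $\wh\Omega^\circ$ lie on nearby contours, and Cauchy's theorem shows that these give the same value. Thus $u$ is holomorphic. Taking $\psi=0$ shows that $Lu=S$ on $\bC\times\R$. By the identity theorem, applied after testing in $x$, we have $Lu=S$ on $\wh\Omega^\circ$ as well.

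It remains to prove regularity on each contour. By Cauchy and elliptic estimates, the first derivatives of $G$ in $(x,\zeta)$ satisfy the bound of Lemma \ref{kernel} with an extra factor $1/\min(\Delta,r)$. This singularity is still integrable, so the restriction of $u$ to the contour is $C^1$. It solves the elliptic equation obtained from \eqref{along} on both sides of the Lipschitz hypersurface $\{c_0r=h(\xi)\}$. It is therefore a weak solution across this hypersurface, and the Schauder estimates give $\|u\|_{2,r}\leq Cr^s$.
\end{proof}

Fix a smooth function $\chi(r)$ with values in $[0,1]$, equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$.

\begin{lemma}\label{perturb}
There is $\bar\delta>0$ with the following property. Let $f$ be holomorphic on $\wh\Omega$ with $[f]_r\leq\bar\delta$ for $r\geq1/2$, and let $\|S\|_{\cX^0_{\beta-2}(\Omega)}\leq\b ar\delta/C$. Then
\[
Lz=\chi\,(Q(f+z)-Q(f))+S
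\]
has a unique solution with $\|z\|_{\cX^2_\beta(\Omega)}\leq\bar\delta$, and $\|z\|_{\cX^2_\beta(\Omega)}\leq C\|S\|_{\cX^0_{\beta-2}(\Omega)}$.
\end{lemma}

\begin{proof}
For $r\geq1/2$ we have $[z]_r\leq C\|z\|_{\cX^2_\beta}$. By \eqref{Qest}, the first term on the right is $C\bar\delta$-Lipschitz as a map from this ball to $\cX^0_{\beta-2}$. Apply Proposition \ref{iso} and the contraction principle.
\end{proof}

By the uniqueness statement for $\Omega=\emptyset$, the solution $z$ extends the small solution of the same problem on $\bC\times\R$. We will use this, and the dilated versions of the lemma, without comment.

\subsection{A fiberwise estimate}
The next lemma expresses the spectral gaps of the fiber.

\begin{lemma}\label{fiber}
Let $0<R\leq g$ and $\omega(r)=(r/R)^\beta+(r/R)^{1+a}$. Let $z$ be a function on $\bC\cap\{r\leq2g\}$ with $\|z\|_{2,r}=O(r^\beta)$ as $r\to0$, and with $\pi_jz=0$ at $r=R$ for $j=1,2,3$. Then
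\[
\sup_{r\leq g}\frac{\|z\|_{2,r}}{\omega(r)}\leq C\sup_{r\leq g}\frac{r^2\|L_\bC z\|_{0,r}}{\omega(r)}+C\sup_{g/4\leq r\leq g}\frac{\|z\|_{2,r}}{\omega(r)} .
\]
\end{lemma}

\begin{proof}
Normalize the two suprema on the right to be at most $1$. For $j\leq3$, put $v=(r\de_r-\gamma_j^+)\pi_jz$. Then $(r\de_r-\gamma_j^-)v=O(\omega)$ and $v=O(r^\beta)$. Since $\gamma_j^-<\beta$, integration from $0$ gives $v=O(\omega)$. Since $\beta<\gamma_j^+<1+a$, integration from $R$ in both directions gives $\pi_jz=O(\omega)$.

Let $N(r)$ be the $L^2(\Sigma)$ norm of the remaining part of $z$. Where it is positive, it satisfies
\[
r^2N''+(n-1)rN'-\gamma_4^+(\gamma_4^++n-2)N\geq-C\omega .
\]
Both exponents in $\omega$ lie in $(\gamma_4^-,\gamma_4^+)$. Comparing with $C\omega+tr^{\gamma_4^-}$ and letting $t\to0$ gives $N\leq C\omega$. The lemma follows from the interior Schauder estimates.
\end{proof}

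\section{Selection of the obstruction function}\label{s:obstr}

From now on $M$ is as in Theorem \ref{thmA}, and $r_l=2^{-l}$. We use four small constants
\[
\delta\gg\delta_0\gg\delta_1\gg\eta_0 .
\]
The ratios $\delta/\delta_0$ and $\delta_0/\delta_1$ are large constants depending only on $\bC$. Then $\delta$ is chosen small, and finally $\eta_0$ is chosen small, depending on all of these and on $M$.

\subsection{Model solutions}
For a function $u$ on $\bC$ and $p\in\C^{n+1}$, put $Q_p(u)=Q(u+y\,p\cdot\nu)$. This does not depend on $y$.

\begin{lemma}\label{models}
There are even functions $u_q$ and $\Phi_q$ on $\bC$, homogeneous of degrees $1$ and $\gamma$, which depend holomorphically on $q=(A,p)$ near $0$ in $(\cV_3\otimes\C)\times\C^{n+1}$ and satisfy $u_0=0$, $\Phi_0=r^\gamma$, $\pi_3u_q=rA$, and
\begin{equation}\label{modeleq}
L_\bC u_q=Q_p(u_q),\qquad L_\bC\Phi_q=DQ_p(u_q)\Phi_q .
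\end{equation}
For real $q$, the function $u_q+y\,p\cdot\nu$ parametrizes $\mathcal R_q(\bC\times\R)$ for a rotation $\mathcal R_q$ within $C|q|$ of the identity. The normal component of $\Phi_q\nu$ along this cylinder is the $\gamma$-th power of the distance to its axis.
\end{lemma}

\begin{proof}
A small rotation of $\bC\times\R$ has axis $\R(p,1)$ for some $p$. Its slice at $y=0$ is a quadric cone, hence the normal graph over $\bC$ of an even function $u$ of degree $1$. Since $u$ is even, $\bc_u=0$, and so $u+y\,p\cdot\nu$ parametrizes the cylinder. By the inverse function theorem, $\pi_3u|_\Sigma$ and $p$ are analytic coordinates on the space of these cylinders. Define $\Phi_q$ by the last sentence of the lemma. Then \eqref{modeleq} holds for real $q$, because the cylinder is minimal and the $\gamma$-th power of the distance to its axis is a Jacobi field. Both functions are given by explicit formulas that are analytic in the rotation. They therefore extend to complex $q$, and \eqref{modeleq} persists.
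\end{proof}

\subsection{Truncated solutions}
Say that $M$ is \emph{conical} at $(c,y,r)$ if, in the region
\[
\{(x,y'):r/8<|x-c|<8r,\ |y'-y|<4r\},
\]
it is the multiplicity one normal graph over a piece of $(c+\bC)\times\R$ of a function $u$ with $|u|/r+|\nabla u|\leq\delta_0$. By Allard's theorem \cite{Al}, after a dilation we may assume that $M$ is conical at $(0,y,r)$ whenever $r\leq1$ and $|y|\leq2r$.

For $|y|\leq1$, let $r_*(y)$ be the infimum of those $r_l$ for which there are centers $x_0=0,x_1,\dots,x_l$ with $|x_{j+1}-x_j|\leq r_j/10$ such that $M$ is conical at each $(x_j,y,r_j)$. The hypothesis of Theorem \ref{thmA} gives
\begin{equation}\label{rstar}
r_*(0)=0,\qquad r_*(y)=o(|y|)\quad\text{as }y\to0 .
\end{equation}
Let $U=\{|y|\leq1,\ r_*(y)\leq r\leq1\}\subset\bC\times\R$.

\begin{lemma}\label{F}
There is a smooth real function $F$ on $\bC\times\R$, with $|\nabla^jV_F|\leq C_j\delta_0r^{1-j}$ for $j\geq1$, that has the following properties.
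\begin{enumerate}
\item $X_F$ maps a neighborhood of $U$ into $M$. In particular $e:=LF-Q(F)$ vanishes on $U$.
\item If $r_*(y)\leq r_l$, then every $(x,y)\in\spt M$ with $2r_l\leq|x-\bc_F(r_l,y)|\leq1/2$ is a regular point of multiplicity one and lies in $X_F(U)$.
\item $|F|\leq C(r+|y|)$, and $r_l^{-1}F(r_l\,\cdot)\to0$ locally smoothly as $l\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $M$ is conical at $(x_j,y,r_j)$, and let $r_j/4\leq r\leq4r_j$ and $|y'-y|\leq3r_j$. For $c$ within a small multiple of $r_j$ of $x_j$, the slice of $M$ over $y'$ is locally the normal graph of a function $u_c$ over $c+\bC$, and $\de_cu_c$ is close to $-\nu$. So there is a unique such $c=c(r,y')$ with $\pi_2u_c(r,\cdot)=0$, and $|c-x_j|\leq C\delta_0r_j$. Put $F=c\cdot\nu+u_c$ at $(r,y')$. The derivative bounds follow from interior estimates for minimal graphs.

If two such boxes in the $(r,y)$ half-plane overlap, then by induction on the level the corresponding centers are within $C\delta_0r$ of each other. So the two definitions of $F$ agree. Any two points of the union of the boxes can be joined within it by a path of comparable length, by first increasing $r$. Hence $\bc_F$ is $C\delta_0$-Lipschitz on this union.

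Extend $\bc_F$ to a Lipschitz function on the half-plane and mollify it at scale $r$, obtaining $\hat\bc$. Choose a cutoff $\zeta(r,y)$ that is supported in the union of the boxes, equals $1$ near $U$, and satisfies $|\nabla^j\zeta|\leq C_jr^{-j}$. Replace $F$ by $\zeta F+(1-\zeta)\hat\bc\cdot\nu$. This gives (1). Property (2) holds because the annuli at the levels $0,\dots,l$ cover the region in question. Property (3) follows from \eqref{rstar} and the convergence of the dilations of $M$.
\end{proof}

Let $\chi_l=\chi(r/r_l)$. We define the \emph{truncated solution} $f_l$ on $\bC\times\R$ by
\begin{equation}\label{trunc}
Lf_l=\chi_l\,(Q(f_l)+e).
\end{equation}
More precisely, we solve for $f_l-F$ by Lemma \ref{perturb}, with $\Omega=\emptyset$, $f=F$ and $S=-(1-\chi_l)LF$. As $\|LF\|_{0,r}\leq C\delta_0/r$, we obtain
\begin{equation}\label{realest}
\|f_l-F\|_{2,r}\leq C\delta_0r_l(r/r_l)^\beta,\qquad[f_l]_r\leq C\delta_0\max\{1,(r/r_l)^{\beta-1}\}
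\end{equation}
on $\bC\times\R$. Put $\mathfrak m(t)=\frac12t^{\beta-1}$ for $t\leq1$ and $\mathfrak m(t)=1-\frac1{2t}$ for $t\geq1$.

\begin{definition}
A domain $\Omega$ with $h\leq c_0$ and $\Omega\cap\R\subset[-1,1]$ is \emph{good at level $l$} if $r_*\leq r_l$ on $\Omega\cap\R$, and $f_l$ extends holomorphically to $\wh\Omega$ with
\begin{equation}\label{good}
[f_l]_r\leq\delta\,\mathfrak m(r/r_l)\qquad\text{for all }r>0 .
\end{equation}
\end{definition}

Subdomains of good domains are good. If $\Omega$ is good, then $\chi_le=0$ at the real points of $\wh\Omega^\circ$. We extend $\chi_le$ by zero, and \eqref{trunc} then holds on $\wh\Omega$.

\begin{lemma}\label{increment}
Let $\Omega$ be good at level $l$, and suppose that $r_*\leq r_{l+1}$ on $\Omega\cap\R$. Then $f_{l+1}$ extends holomorphically to $\wh\Omega$, and
\[
\|f_{l+1}-f_l\|_{2,r}\leq C(\delta_0+\delta^2)\,r_l(r/r_l)^\beta .
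\]
\end{lemma}

\begin{proof}
The difference $z=f_{l+1}-f_l$ solves
\[
Lz=\chi_{l+1}(Q(f_l+z)-Q(f_l))+(\chi_{l+1}-\chi_l)(Q(f_l)+e).
\]
The last term is holomorphic on $\wh\Omega$, is supported in $\{r_{l+1}\leq r\leq2r_l\}$, and has norm at most $C(\delta^2+\delta_0)/r_l$ there. Apply Lemma \ref{perturb}.
\end{proof}

\begin{lemma}\label{start}
For every $R$, the diamond $\Dia(0,Rr_l)$ is good at level $l$ for all large $l$. Moreover, $r_l^{-1}f_l(r_l\,\cdot)\to0$ locally uniformly on the set $\wh{\Dia(0,R)}$.
\end{lemma}

\begin{proof}
The condition on $r_*$ follows from \eqref{rstar}. Dilate so that $r_l=1$. By \eqref{realest}, $f_l-F$ is bounded in $\cX^2_\beta(\emptyset)$. The function $L(f_l-F)$ is $O(r^{-1})$ for $r\leq2$ and $O(r^{\beta-2})$ for $r\geq2$, so $f_l-F$ is also bounded in $\cX^2_{\beta+1/4}(\emptyset)$. For small $\delta_0$ the same bounds hold with H\"older exponent $3/4$ in place of $1/2$. By Lemma \ref{F}(3), any subsequential limit $z$ solves $Lz=\chi Q(z)$, and so $z=0$ by Lemma \ref{perturb}. It follows that $\zeta f_l\to0$ in $\cX^2_\beta(\emptyset)$ for every $\zeta(r,y)\in C_c^\infty(\R^2)$.

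Choose $\zeta$ equal to $1$ on a large neighborhood of the region where the contours for $\Dia(0,R)$ can be nonzero. Then $f=(1-\zeta)f_l$ extends by zero to a holomorphic function. The function $z=\zeta f_l$ solves the equation of Lemma \ref{perturb} with
\[
S=Lz-\chi(Q(f_l)-Q(f)).
\]
This source tends to $0$ in $\cX^0_{\beta-2}$ and vanishes on the region just mentioned. Hence $z$ extends holomorphically, with norm tending to $0$. Together with \eqref{realest} and $\delta_0\ll\delta$, this gives \eqref{good}.
\end{proof}

\subsection{The expansion}
We now split off three functions on the base. Two of them describe the position of the cone, and the third is the obstruction. Given a level $l$ and a \emph{gap} $g>0$, we always write $\eta=r_l/g$.

\begin{theorem}\label{expansion}
Let $\Omega$ be good at level $l$ and let $\eta\leq\eta_0$. There are holomorphic functions $\bc$, $q=(A,p)$ and $w$ on $\Omega_g$, real at real points, whose values at $y$ depend only on $y$, $l$ and $g$, with the following properties.
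\begin{enumerate}
\item $m:=|q|+r_l^{\gamma-1}|w|\leq C\delta$.
\item For $y\in\Omega_g$, the remainder $z=f_l(\cdot,y)-\bc\cdot\nu-u_q-w\Phi_q$ satisfies
\begin{equation}\label{remainder}
\|z\|_{2,r}\leq C\delta\big(\delta\,r_l(r/r_l)^\beta+r(r/g)^a\big)\qquad\text{for }r\leq g .
\end{equation}
\item Let $\bc',q',w'$ be associated with a domain $\Omega'$ that is good at level $l'\in\{l,l+1\}$, and with a gap $g'$ such that $\eta'=r_{l'}/g'\leq\eta_0$. Then, on $\Omega_g\cap\Omega'_{g'}$,
\begin{equation}\label{compare}
r_l^{-1}|\bc-\bc'|+|q-q'|+r_l^{\gamma-1}|w-w'|\leq C_\delta\max\{\eta,\eta'\}^\ve .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Dilate so that $r_l=1$, write $f=f_l$, and fix $y\in\Omega_g$.

\emph{Step 1: the equation on the fiber.} Put $p=\de_y\bc_f(1,y)$. By \eqref{good}, $\|V_f-\bc_f(1,\cdot)\|_{2,r}\leq C\delta\max\{r,r^\beta\}$ on each fiber over the disc \eqref{disc}. The Cauchy estimates give, for $r\leq g$,
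\begin{equation}\label{cauchy}
\|\de_yV_f-p\|_{2,r}\leq C\delta\eta\max\{r,r^\beta\},\qquad\|\de_y\nabla V_f\|_{1,r}\leq C\delta\eta\max\{1,r^{\beta-1}\}.
\end{equation}
Hence $f(\cdot,y)$ solves
\begin{equation}\label{fibereq}
L_\bC f=\chi Q_p(f)+S,\qquad\|S\|_{0,r}\leq C\delta\eta\max\{1,r^{\beta-1}\}.
\end{equation}

\emph{Step 2: the coefficients.} For $R'\in[1,g]$, define $\bc=\bc_f(R',y)$, and define $A$ and $w$ by requiring that $\pi_1z=\pi_3z=0$ at $r=R'$. The map
\begin{equation}\label{match}
(A,t)\mapsto(\pi_3+\pi_1)(u_q+t\Phi_q)|_{r=1}
\end{equation}
is a local biholomorphism at $0$, depending holomorphically on $p$. So $A$ and $t=wR'^{\gamma-1}$ are uniquely determined, are $O(\delta)$, and are holomorphic in $y$ and continuous in $R'$. Since $u_q$ and $\Phi_q$ are even, $\pi_2z=0$ at $r=R'$ as well. The functions of the theorem are obtained by taking $R'=R$, where
\begin{equation}\label{balance}
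\eta^aR^{1+a}=\delta R^\beta .
\end{equation}
For small $\eta_0$ we have $2\leq R\leq g$.

\emph{Step 3: the remainder.} Let $R'\in[1,R]$, and suppose that $|w|\leq C_1\delta$. Put $f^0=u_q+w\Phi_q$. Then
\[
L_\bC z=\chi(Q_p(f)-Q_p(f^0))+(\chi Q_p(f^0)-L_\bC f^0)+S .
\]
We estimate the three terms, with constants that may depend on $C_1$. The first has norm at most $C\delta r^{-2}\|z\|_{2,r}$, by \eqref{Qest} and because $Q_p$ is unchanged by adding $\bc\cdot\nu$. By \eqref{modeleq}, the second is $O(\delta^2r^{2\gamma-3})$ for $r\geq2$ and $O(\delta^2r^{\gamma-2})$ for $r\leq2$. Since $2\gamma-1<\beta<\gamma$, it is $O(\delta^2r^{\beta-2})$. Let
\[
\omega'(r)=\delta r^\beta+\delta R'^{\beta-1-a}r^{1+a}\geq\delta r^\beta+\eta^ar^{1+a}.
\]
Using \eqref{fibereq} and $\eta\leq\delta$, we find that the second and third terms are $O(\delta r^{-2}\omega')$. For $r\in[g/4,g]$ we have $\|z\|_{2,r}\leq C\delta g\leq C\delta\omega'(r)$. Also $\|z\|_{2,r}=O(r^\beta)$ as $r\to0$, by \eqref{good}. So Lemma \ref{fiber} applies. Absorbing the first term, we get
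\begin{equation}\label{zest}
\|z\|_{2,r}\leq C\delta\,\omega'(r).
\end{equation}

Now apply $\pi_1$ to the definition of $z$ at $r=1$. As $\omega'(1)\leq2\delta$, this gives $|w|\leq C_2\delta+C(C_1)\delta^2$, where $C_2$ is independent of $C_1$. For $R'=1$, Step 2 gives $|w|\leq C_2\delta$, after increasing $C_2$. Choose $C_1=2C_2$ and $\delta$ small. By continuity in $R'$, the bound $|w|\leq C_1\delta$ holds on all of $[1,R]$. For $R'=R$, this bound and \eqref{zest} are (1) and (2).

\emph{Step 4: comparison.} In this step constants may depend on $\delta$. Let $\eta_*=\max\{\eta,\eta'\}$, and let $R_0$ be the smaller of the two matching radii. By \eqref{balance}, $R_0$ is comparable to $\eta_*^{-a/(1+a-\beta)}$. At $r=R_0$ both remainders are $O(R_0^\beta)$. So is $f_{l'}-f_l$, by Lemma \ref{increment} applied to $\Omega\cap\Omega'$. Projecting to $\cV_2$ gives $|\bc-\bc'|\leq CR_0^\beta$.

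The function $\bc_{f_l}(1,\cdot)-\bc_{f_{l'}}(r_{l'},\cdot)$ is bounded on a disc of radius $1/(C\eta_*)$ around $y$. Hence $|p-p'|\leq C\eta_*\leq CR_0^{\beta-1}$. Projecting to $\cV_1\oplus\cV_3$ and inverting \eqref{match}, we obtain
\[
|A-A'|+|w-w'|R_0^{\gamma-1}\leq CR_0^{\beta-1}.
\]
So the left side of \eqref{compare} is at most $CR_0^{\beta-\gamma}\leq C\eta_*^\ve$.
\end{proof}

We record two consequences. First, at real points of $\Omega_g$, \eqref{realest} and \eqref{remainder} give
\begin{equation}\label{centers}
|\bc(y)-\bc_F(r_l,y)|\leq C\delta r_l .
\end{equation}
Second, for each $R$,
\begin{equation}\label{msmall}
m\leq o(1)+C_\delta\eta^\ve\qquad\text{on }\Omega_g\cap\Dia(0,Rr_l),
\end{equation}
where $o(1)\to0$ as $l\to\infty$, independently of $\Omega$ and $g$. Indeed, for fixed large $R'$, consider the diamond $\Dia(0,(R+R')r_l)$ with gap $R'r_l$. Its coefficients are determined by $f_l$ at radii comparable to $r_l$, so for it $m\to0$ by Lemma \ref{start}. Now apply \eqref{compare} and let $R'\to\infty$.

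\subsection{Blowup and a Liouville theorem}
The cone $\bC$ is strictly stable and strictly minimizing, see \cite{HS,Li,ES}. By Hardt-Simon \cite{HS}, $\R^{n+1}$ is therefore foliated by minimal hypersurfaces $H_t$, $t\in\R$, with $H_0=\bC$ and $\lambda H_t=H_{\lambda^{1-\gamma}t}$. For $t\neq0$ the leaf $H_t$ is smooth and connected, and near infinity it is the normal graph over $\bC$ of $tr^\gamma+o(r^\gamma)$.

\begin{lemma}\label{liouville}
Let $M_\infty$ be a stationary integral varifold in $\R^{n+2}$ with bounded area ratios. Suppose that outside a tube $\{|x|\leq R\}$ it is the multiplicity one normal graph over a piece of $\bC\times\R$ of a function $wr^\gamma+O(r^\beta)$, uniformly in $y$, with $w\in\R$. Then $M_\infty=H_w\times\R$.
\end{lemma}

\begin{proof}
Define a continuous function $\tau$ by $x\in H_{\tau(x)}$. On $\spt M_\infty$ we have $\tau\to w$ uniformly as $|x|\to\infty$. Suppose that $t=\sup\tau>w$. Translating in $y$ and passing to a limit, we may assume that the supremum is attained. If it is attained at a regular point of $H_t\times\R$, then $\spt M_\infty\supset H_t\times\R$ by the maximum principle of Solomon-White \cite{SW}. This contradicts $\tau\to w$. Otherwise $t=0$, and $\spt M_\infty$ meets $\bC\times\R$ in a nonempty subset of the axis. This contradicts Ilmanen's theorem \cite{Il} that two stationary integral $(n+1)$-varifolds in $\R^{n+2}$ are disjoint if their supports meet in an $\mathcal H^{n-1}$-null set. So $\tau\leq w$, and in the same way $\tau\geq w$. The constancy theorem finishes the proof.
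\end{proof}

\begin{proposition}\label{blowup}
Consider a sequence of good domains, with levels $l_i$ and gaps $g_i$ such that $\eta_i\to0$, and real points $y_i\in(\Omega_i)_{2g_i}$. Suppose that $q(y_i)\to q_\infty$ and $r_{l_i}^{\gamma-1}w(y_i)\to w_\infty$. Then
\[
r_{l_i}^{-1}\big(M-(\bc(y_i),y_i)\big)\to\mathcal R_{q_\infty}(H_{w_\infty}\times\R)
\]
as varifolds, with multiplicity one.
\end{proposition}

\begin{proof}
Translate and dilate as indicated. By the monotonicity formula, a subsequence converges to a stationary integral varifold $M_\infty$ with bounded area ratios. By Theorem \ref{expansion}(1) and the Cauchy estimates, $q$ and $w$ converge to constants on bounded intervals. By \eqref{cauchy} and \eqref{balance}, $\de_y\bc=p+O(\eta_iR)$ and $\eta_iR\to0$, so $\bc$ converges to $yp_\infty$. Now \eqref{realest} and \eqref{remainder} show that for $r\geq1$ the functions $F$ subconverge to
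\[
y\,p_\infty\cdot\nu+u_{q_\infty}+w_\infty\Phi_{q_\infty}+O(r^\beta),
\]
with an error that is uniform in $y\in\R$. By Lemma \ref{F}(2) and \eqref{centers}, this function parametrizes all of $M_\infty$ outside a tube around $\R(p_\infty,1)$, with multiplicity one. By Lemma \ref{models} and $2\gamma-1<\beta$, the varifold $\mathcal R_{q_\infty}^{-1}M_\infty$ satisfies the hypotheses of Lemma \ref{liouville} with $w=w_\infty$.
\end{proof}

\subsection{Passing to the next scale}

\begin{proposition}\label{next}
Let $\Omega$ be good at level $l$ and let $\eta\leq\eta_0$. Every domain $\Omega'\subset\Omega_{2g}$ on which $m\leq\delta_1$ is good at level $l+1$.
\end{proposition}

\begin{proof}
Dilate so that $r_l=1$. If $|q|+|w|\leq\delta_1$, then $\mathcal R_q(H_w\times\R)$ is conical at $(0,0,1/2)$ with $C\delta_1\leq\delta_0/2$ in place of $\delta_0$. Choose $\eta_0$ small. By Proposition \ref{blowup} and Allard's theorem, arguing by contradiction, $M$ is conical at $(\bc(y),y,r_{l+1})$ for every $y\in\Omega'\cap\R$. By \eqref{centers}, $\bc(y)$ is admissible as the next center. So $r_*\leq r_{l+1}$ on $\Omega'\cap\R$.

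From now on all norms refer to $\Omega'$. By Lemma \ref{increment},
\begin{equation}\label{incr}
[f_{l+1}-f_l]_r\leq C(\delta_0+\delta^2)r^{\beta-1}.
\end{equation}
We may assume that $C(\delta_0+\delta^2)\leq\delta/4$. For $r\geq1$ we get
\[
[f_{l+1}]_r\leq\delta\Big(1-\frac1{2r}\Big)+\frac\delta{4r}=\delta\,\mathfrak m(2r).
\]

Now let $r\leq1$ and consider a box at height $r$. If the box does not lie over any point of $\Omega'\cap\R$, it is real and \eqref{realest} applies. Otherwise its $y$-coordinates are within distance $C$ of $\Omega'$, and there $m\leq\delta_1+C\eta$ by the Cauchy estimates. We bound the derivatives of $V_{f_l}$ along the fibers by \eqref{remainder}, and those involving $y$ by \eqref{cauchy}. In both cases, using also \eqref{incr},
\[
[f_{l+1}]_r\leq C(\delta_0+\delta_1+\delta^2+\eta^a)r^{\beta-1}.
\]
By the choice of the constants, this is at most $\delta\,\mathfrak m(2r)$.
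\end{proof}

\section{The unique continuation theorem}\label{s:UC}

The small constants are now fixed, and $C$ and $c>0$ may depend on them. We put
\[
s_l=r_l^{1-\gamma},\qquad\vartheta=s_{l+1}/s_l=2^{\gamma-1}.
\]

\subsection{Finite and infinite order}

\begin{proposition}\label{dichotomy}
If the origin is not an isolated point of $\sing M$, then for every $\alpha>0$ the diamond $\Dia(0,r_l^\alpha)$ is good at level $l$ for all large $l$.
\end{proposition}

\begin{proof}
Fix $\alpha\in(0,1)$ with $(1-\gamma)/\alpha\notin\N$, and put $\lambda=2^{-\alpha}$ and $d=\lfloor(1-\gamma)/\alpha\rfloor$. Thus
\begin{equation}\label{d}
\vartheta^{-1}\lambda^{d+1}<1<\vartheta^{-1}\lambda^d .
\end{equation}
It suffices to show that $\Dia(0,cr_l^\alpha)$ is good at level $l$ for all large $l$, for some $c>0$.

\emph{Step 1: a sequence of diamonds.} Take $R_1$ large and then $l_1$ large, and let $\rho_{l_1}=R_1r_{l_1}$. By Lemma \ref{start}, $\Dia(0,\rho_{l_1})$ is good at level $l_1$. Suppose that $\Dia(0,\rho_l)$ is good at level $l$ and $\rho_l\geq R_1r_l$. Let $q_l,w_l,m_l$ be the functions associated with the gap $g_l=(1-\lambda)\rho_l/2$. Define $\rho_{l+1}$ as the largest $\rho\leq\lambda\rho_l$ such that $m_l\leq\delta_1$ on $\Dia(0,\rho)$. By Proposition \ref{next}, $\Dia(0,\rho_{l+1})$ is good at level $l+1$.

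By \eqref{msmall}, $\rho_{l+1}\geq\min\{\lambda\rho_l,Rr_l\}$. This holds for $R=R_1$ and all $l\geq l_1$, and for each $R$ once $l$ is large. Since $2\lambda>1$, the construction continues forever and $\rho_l/r_l\to\infty$. In particular $\eta_l\to0$ and $m_l(0)\to0$.

On $\Dia'=\Dia(0,(1+\lambda)/2)$ consider the bounded holomorphic functions
\[
P_l(z)=q_l(\rho_lz),\qquad W_l(z)=s_l^{-1}w_l(\rho_lz).
\]
They tend to $0$ at $z=0$. So $\lambda_l=\rho_{l+1}/\rho_l$ lies in $[c,\lambda]$, by the Schwarz lemma. By \eqref{compare}, uniformly on $\Dia'$,
\begin{equation}\label{recursion}
P_{l+1}(z)=P_l(\lambda_lz)+o(1),\qquad W_{l+1}(z)=\vartheta^{-1}W_l(\lambda_lz)+o(1).
\end{equation}

\emph{Step 2: reduction to polynomials.} Let $\sum_{j\leq d}t_{l,j}z^j$ be the Taylor polynomial of $W_l$ of degree $d$. Iterating \eqref{recursion} $k$ times gives
\[
\sup_{\Dia'}|P_l|\leq C\lambda^k+o(1),\qquad\sup_{\Dia'}\Big|W_l-\sum_{j\leq d}t_{l,j}z^j\Big|\leq C(\vartheta^{-1}\lambda^{d+1})^k+o(1).
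\]
By \eqref{d}, both left sides tend to $0$. Moreover
\[
t_{l+1,j}=\vartheta^{-1}\lambda_l^jt_{l,j}+o(1).
\]
If all $t_{l,j}$ tend to $0$, then $\sup m_l\to0$. In that case $\lambda_l=\lambda$ for large $l$, and we are done.

\emph{Step 3: a nonzero coefficient.} Otherwise let $j$ be the least index with $\limsup_l|t_{l,j}|>0$, and put $S_l=\max_{j\leq i\leq d}|t_{l,i}|$. If $\lambda_l=\lambda$, then $S_{l+1}\geq\vartheta^{-1}\lambda^dS_l-o(1)$. If $\lambda_l<\lambda$, then $m_l$ attains the value $\delta_1$ in $\Dia(0,\lambda\rho_l)$; for large $l$ this forces $S_l\geq c$, and hence $S_{l+1}\geq c'>0$. By \eqref{d} it follows that $\liminf S_l>0$. The ratio $\varrho_l=|t_{l,j}|/S_l$ then satisfies
\[
\varrho_{l+1}\geq\min\{1,\varrho_l/\lambda\}-o(1).
\]
Since $\limsup\varrho_l>0$, we get $\varrho_l\to1$, and so $\liminf|t_{l,j}|>0$. Therefore, for a small $z_0\in(0,\lambda)$, the function $|W_l|$ is bounded below on $\{cz_0\leq|z|\leq z_0\}$, uniformly for large $l$. Here $c$ is the lower bound for $\lambda_l$.

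Let $(x_i,y_i)\to0$ be singular points different from the origin. By Lemma \ref{F}(2) and $r_*(0)=0$, we have $y_i\neq0$. Choose $l_i$ with $cz_0\leq|y_i|/\rho_{l_i}\leq z_0$. By Lemma \ref{F}(2) and \eqref{centers}, $|x_i-\bc(y_i)|\leq Cr_{l_i}$. Proposition \ref{blowup} applies to a subsequence, with $w_\infty\neq0$, so the limit is smooth with multiplicity one. By Allard's theorem $(x_i,y_i)$ is regular for large $i$. This contradiction shows that the case of Step 3 does not occur.
\end{proof}

\subsection{A weight on a lens}
Let
\[
D=\{y\in\C:|y|^2+2|\Im y|<1\},\qquad B(y)=\frac{2y}{1+y^2}.
\]
The set $D$ is a convex lens with right-angled corners at $\pm1$. We have
\begin{equation}\label{T}
|B(y)|^{-2}=1+T(y),\qquad T(y)=\frac{(1-|y|^2)^2-4(\Im y)^2}{4|y|^2},
\end{equation}
and $B$ maps $D$ conformally onto the unit disc. Put $\varphi=|B|$ on $D$ and $\varphi=1$ elsewhere. This function is Lipschitz on $\C$. By the Schwarz lemma and \eqref{T}, for $y\in D$ and $0<t<1$,
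\begin{equation}\label{phi}
|y|\leq\varphi(y),\qquad\varphi(ty)\leq\varphi(y),\qquad\varphi((1-t)y)\leq1-ct^2 .
\end{equation}
Let $\Dia_y$ be the closed diamond with center $\Re y$ and radius $|\Im y|/\kappa$. A domain that contains $y$ must contain $\Dia_y$. The next lemma says that the weight varies little on this set.

\begin{lemma}\label{shadow}
If $y\in D$ and $y'\in\Dia_y$, then $\varphi(y')\leq\varphi(y)^{1/K_0}$.
\end{lemma}

\begin{proof}
Put $v=|\Im y|$, $v'=|\Im y'|$ and $t=v-v'\geq0$. Then $|\Re y'|\leq|\Re y|+t/\kappa$. Since $t^2\leq v^2-v'^2$,
\[
|y'|^2\leq|y|^2+2|\Re y|\,t/\kappa\leq(1+1/\kappa)|y|^2 .
\]
Put $N=1-|y|^2>2v$ and $N'=1-|y'|^2$. Then $N'\geq N-2t/\kappa>2v'$, so $y'\in D$. Furthermore
\[
N'^2-4v'^2\geq N^2-4v^2+4tv-4Nt/\kappa .
\]
As $\kappa\geq2$ and $4t\leq N+2v$,
\[
4Nt/\kappa=4t(N-2v)/\kappa+8tv/\kappa\leq(N^2-4v^2)/\kappa+4tv .
\]
Combining these inequalities gives $T(y')\geq T(y)/K_0$. The lemma follows from \eqref{T} and the concavity of $\log(1+T)$.
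\end{proof}

\subsection{Statement and proof of the theorem}
Let $b=\ve/4$. From now on the gap at level $l$ is $g_l=r_l^b$. We write $\bc_l,q_l,w_l,m_l$ for the corresponding functions.

\begin{theorem}\label{UC}
Suppose that for every $\alpha>0$ the diamond $\Dia(0,r_l^\alpha)$ is good at level $l$ for all large $l$. Then there are a disc $D_\infty$ centered at $0$, and domains $\Omega_l$ that are good at level $l$, such that $D_\infty\subset(\Omega_l)_{2g_l}$ for all large $l$. Moreover $s_l^{-1}w_l\to0$ uniformly on $D_\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: flatness at the origin.} For $0<\alpha<b$ and large $l$, the functions $q_l$ and $s_l^{-1}w_l$ are holomorphic and bounded on $\Dia(0,r_l^{\alpha/2}/2)$. By \eqref{msmall} they tend to $0$ at the origin. The Schwarz lemma and the Cauchy estimates give
\begin{equation}\label{flat}
\sup_{\Dia(0,r_l^\alpha)}m_l\to0,\qquad\de_y^jw_l(0)\to0\quad\text{for every }j\geq0 .
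\end{equation}
For the second statement we take $\alpha$ small depending on $j$.

\emph{Step 2: the domains.} We will choose $N_0$ large, then $\alpha<\min\{b,(1-\gamma)/N_0\}$, and then $l_0$ large. No constant $C$ below depends on these choices. Put $\rho_l=r_l^\alpha$, $c_2=\delta_1/4$ and $\Omega_{l_0}=\Dia(0,\rho_{l_0})$. Define $\Omega_{l+1}$ as the union of all diamonds in $(\Omega_l)_{2g_l}$ on which $|w_l|\leq2c_2s_l$.

The numbers $\eta_l^\ve=r_l^{(1-b)\ve}$ are summable. So \eqref{compare} and \eqref{flat} give $|q_l|\leq\delta_1/2$ on $(\Omega_l)_{g_l}$, as long as the domains up to level $l$ are good. By Proposition \ref{next} and induction, every $\Omega_l$ is good at level $l$. Since $\rho_l-\rho_{l+1}\geq2g_l$, \eqref{flat} also gives
\begin{equation}\label{chain}
\Dia(0,\rho_l)\subset\Omega_l\qquad\text{for all }l\geq l_0 .
\end{equation}

\emph{Step 3: an almost holomorphic function.} Choose Lipschitz cutoffs $\zeta_l$ that are supported in $(\Omega_l)_{g_l}$, equal $1$ on $(\Omega_l)_{2g_l}$, and satisfy $|\nabla\zeta_l|\leq C/g_l$. On $(\Omega_{l_0})_{g_{l_0}}$ define
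\[
W_i=w_{l_0}+\sum_{l=l_0+1}^i\zeta_l\,(w_l-w_{l-1}),\qquad W=\lim_{i\to\infty}W_i .
\]
By \eqref{compare}, $|w_l-w_{l-1}|\leq Cs_l\eta_l^\ve$. Also $\eta_l^\ve/g_l\leq r_l^{\ve/2}=s_l^\sigma$, by \eqref{exponents}. So the convergence is uniform, $W_l=w_l$ on $(\Omega_l)_{2g_l}$, and
\begin{equation}\label{dbar}
|W-w_l|\leq Cs_l^{1+\sigma}\ \text{ on }(\Omega_l)_{2g_l},\qquad|\db W_i|\leq Cs_l^{1+\sigma}\ \text{ on }\Omega_l\ \text{ for all }i .
\end{equation}
For large $l_0$ we obtain the following criterion.
\begin{equation}\label{criterion}
\parbox{0.82\textwidth}{If $\Dia(\xi,\rho+2g_l)\subset\Omega_l$ and $|W|\leq c_2s_l$ on $\Dia(\xi,\rho)$, then $\Dia(\xi,\rho)\subset\Omega_{l+1}$.}
\end{equation}

\emph{Step 4: the inductive statement.} By \eqref{kappa}, $\theta_1=(1+\sigma)/K_0>1$. Fix $\theta$ with $1<\theta<\min\{\theta_1,2^b\}$, and put
\[
N_l=\lceil N_0\theta^{l-l_0}\rceil,\qquad R_{l_0}=c_2\rho_{l_0}/8,\qquad R_{l+1}=(1-N_l^{-1/3})R_l .
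\]
For large $N_0$ we have $R_l\geq R_{l_0}/2$ for all $l$. Since $\alpha<b$ and $\theta<2^b$, the quantity $\sup_lN_lg_l/R_l$ is as small as we like if $l_0$ is large. We claim that for all $l\geq l_0$,
\begin{equation}\label{H}
R_lD\subset\Omega_l,\qquad|W(y)|\leq c_2s_l\,\varphi(y/R_l)^{N_l}\quad\text{on }R_lD .
\end{equation}

Consider first $l=l_0$. We have $R_{l_0}D\subset\Dia(0,\rho_{l_0+1})$. Let $y\in\Dia(0,\rho_{j+1})\setminus\Dia(0,\rho_{j+2})$ for some $j\geq l_0$. Then $|y|\geq\rho_j/8$. By \eqref{chain}, \eqref{dbar} and the choice of $\alpha$,
\[
|W(y)|\leq s_j\leq s_{l_0}(\rho_j/\rho_{l_0})^{N_0}\leq s_{l_0}(8|y|/\rho_{l_0})^{N_0}.
\]
Together with \eqref{phi}, this proves \eqref{H} for $l=l_0$.

Assume now that \eqref{H} holds for some $l$. Write $N=N_l$, $R=R_l$, $\varphi_R=\varphi(\cdot/R)$ and $\mu=\vartheta^{1/N}$. For large $N_0$ we have $\mu\geq2^{-b}$, and $c/N\leq1-\mu\leq C/N$.

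\emph{Step 5: a lower bound for the later domains.} We show that
\begin{equation}\label{later}
y\in RD,\quad i\geq l,\quad\varphi_R(y)^{1/K_0}\leq\mu^{i-l}\qquad\Longrightarrow\qquad y\in\Omega_i .
\end{equation}
We may assume that $i>l$. Let $G_j=2\sum_{k\geq j}g_k=Cg_j$, and let
\[
\Dia_j=\Dia(\Re y,\ |\Im y|/\kappa+G_j).
\]
For $l\leq j<i$, Lemma \ref{shadow} and the Lipschitz bound for $\varphi$ give, on $\Dia_j$,
\[
\varphi_R\leq\mu^{i-l}+Cg_j/R\leq\mu^{j-l}(\mu+Cg_l/R)<\mu^{j-l}.
\]
The last inequality holds because $Ng_l/R$ is small. For $j=l$ this shows that $\Dia_l\subset RD\subset\Omega_l$. By \eqref{H} it also shows that $|W|\leq c_2s_l\mu^{(j-l)N}=c_2s_j$ on $\Dia_j$. Applying \eqref{criterion} for $j=l,\dots,i-1$, we get $y\in\Dia_i\subset\Omega_i$.

For $y\in RD\setminus\{0\}$, take the largest $i$ allowed in \eqref{later}. Then $s_i\leq Cs_l\varphi_R(y)^{N/K_0}$, and \eqref{dbar} gives
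\begin{equation}\label{gain}
|\db W_k|\leq Cs_l^{1+\sigma}\varphi_R^{\theta_1N}\qquad\text{on }RD,\text{ for all }k .
\end{equation}

\emph{Step 6: improvement of the weight.} Let $N'=\lfloor\theta_1N\rfloor$ and $\Xi_k=W_k\,B(\cdot/R)^{-N'}$. Near $0$ we have $W_k=w_k$, so $\Xi_k$ is meromorphic there. By \eqref{flat}, the coefficients of its principal part $P_k$ tend to $0$ as $k\to\infty$. By \eqref{gain}, $|\db(\Xi_k-P_k)|\leq Cs_l^{1+\sigma}$ on $RD$.

Subtract from $\Xi_k-P_k$ the Cauchy transform of its $\db$-derivative, which is bounded by $Cs_l^{1+\sigma}$, and apply the maximum principle. On $\de(RD)$ we have $|B(\cdot/R)|=1$ and $|W|\leq c_2s_l$. Letting $k\to\infty$, we obtain
\[
|W|\leq(c_2s_l+Cs_l^{1+\sigma})\varphi_R^{N'}\leq2c_2s_l\varphi_R^{N'}\qquad\text{on }RD .
\]

On $R_{l+1}D$, \eqref{phi} gives $\varphi_R\leq1-cN^{-2/3}$ and $\varphi_R\leq\varphi(\cdot/R_{l+1})$. Also $N'-N_{l+1}\geq cN$. So for large $N_0$, on $R_{l+1}D$,
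\[
|W|\leq2c_2s_l\,e^{-cN^{1/3}}\varphi(\cdot/R_{l+1})^{N_{l+1}}\leq c_2s_{l+1}\varphi(\cdot/R_{l+1})^{N_{l+1}} .
\]
Moreover $\varphi_R^{1/K_0}\leq1-cN^{-2/3}\leq\mu$ there, so $R_{l+1}D\subset\Omega_{l+1}$ by \eqref{later}. This proves \eqref{H} for $l+1$.

Finally, let $D_\infty$ be a disc centered at $0$ and contained in $\frac12R_{l_0}D$. By \eqref{H}, $D_\infty\subset\Omega_{l+1}\subset(\Omega_l)_{2g_l}$ for all $l\geq l_0$, and $W=0$ on $D_\infty$. Then \eqref{dbar} gives $|w_l|\leq Cs_l^{1+\sigma}$ on $D_\infty$.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that the origin is not an isolated point of $\sing M$. By Proposition \ref{dichotomy}, Theorem \ref{UC} applies. By \eqref{compare}, the holomorphic functions $\bc_l$ and $q_l$ converge uniformly on $D_\infty$ to holomorphic limits $\bc$ and $q$, which are real on the real axis. Moreover $|\bc_l-\bc|=o(r_l)$.

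Let $y\in D_\infty\cap\R$. Since $s_l^{-1}w_l(y)\to0$, Proposition \ref{blowup} shows that
\[
r_l^{-1}\big(M-(\bc(y),y)\big)\to\mathcal R_{q(y)}(\bC\times\R)
\]
with multiplicity one. So $(\bc(y),y)$ is a singular point with the stated tangent cone. We also have $r_*(y)=0$. By Lemma \ref{F}(2) and \eqref{centers}, all other points of $\spt M$ near the origin in the slice over $y$ are regular. In particular $\bc(0)=0$, and alternative (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Tangent cones of area-minimizing boundaries have multiplicity one. If one of them is a quadratic cylinder, then it is the unique tangent cone at that point, by \cite{Si94,Sz1,FTW}. So Theorem \ref{thmA} applies, and this gives the first assertion. A singular point at which some tangent cone has an isolated singularity is isolated in $\sing M$, by \cite{Si83}. Under the additional hypothesis, $\sing M$ is therefore a closed set which near each of its points is either a single point or an analytic arc. The remaining assertions follow.
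\end{proof}

\end{document}
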